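\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[T1]{fontenc}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calh}{\mathcal{H}}
\newcommand{\call}{\mathcal{L}}
\newcommand{\caln}{\mathcal{N}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\calr}{\mathcal{R}}
\newcommand{\cals}{\mathcal{S}}
\newcommand{\calu}{\mathcal{U}}
\newcommand{\calv}{\mathcal{V}}
\newcommand{\mfa}{\mathfrak{a}}
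\newcommand{\mfb}{\mathfrak{b}}
\newcommand{\mfc}{\mathfrak{c}}
\newcommand{\mff}{\mathfrak{f}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\mfs}{\mathfrak{S}}
\newcommand{\rmn}{\mathrm{N}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\ord}{\mathrm{ord}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\erf}{erf}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\dia}[1]{\langle#1\rangle}
\newcommand{\ov}{\overline}

\title[A unified Stark conjecture with $\ell$-adic Petersson norms]
{Derived Hecke operators and a unified Stark conjecture
with $\ell$-adic Petersson norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

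\begin{document}

\begin{abstract}
We attach an $\ell$-adic Petersson norm to a newform of weight $1$ by
differentiating Coleman's inner product with respect to the weight. We
prove that this norm is the $\ell$-adic regulator of an element of the
$\ell$-adically completed unit group, and that the same element describes
the derived Hecke operators of Harris and Venkatesh. This is Zhang's
unified Stark conjecture with $\R$ replaced by $\Q_\ell$, and it holds for
every newform, including the icosahedral ones. For every dihedral newform,
real or imaginary, we deduce that one algebraic unit gives the
archimedean, mod-$p$, and $\ell$-adic norms. The main tool is a companion
form that exists near the supersingular points for every ordinary form.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Stark's conjecture \cite{stark} predicts that the Petersson norm of a
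newform of weight $1$ is the logarithm of an algebraic unit. Harris and
Venkatesh \cite{hv} predict that the reductions modulo $p$ of such a unit
describe their derived Hecke operators, which send $H^0$ of the Hodge
bundle on a modular curve to $H^1$. Zhang \cite{zhang2} conjectured that
the same unit occurs in both predictions, and proved this for imaginary
dihedral forms. We add a third prediction, an $\ell$-adic Stark formula.
We prove that it is compatible with the derived Hecke operators for all
newforms of weight $1$, and that all three predictions hold with one unit
for all dihedral newforms.

Let $f=\sum a_nq^n$ be a cuspidal newform of weight $1$ for $\Gamma_1(N)$,
with coefficient field $L$ and dual form $f^*=\sum\ov a_nq^n$. Let $\rho_f$
be its Deligne--Serre representation, in which an arithmetic Frobenius at
$p$ has trace $a_p$. Choose a finite Galois extension $E\subset\C$ of $\Q$,
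unramified outside $N$, through which $\rho_f$ factors. Put
$x_\sigma=2\rho_f(\sigma)-\tr\rho_f(\sigma)\in\Ad(\rho_f)$ and
\[
  \calu=\Hom_{\calo_L[\Gal(E/\Q)]}
  \Big(\sum_\sigma\calo_Lx_\sigma,\ \calo_E^\times\otimes\calo_L\Big).
\]
Let $c$ denote complex conjugation. By Dirichlet's unit theorem,
$\calu\otimes\Q$ is a line over $L$ that does not depend on $E$, and
$\Reg_\R(u)=\log|u(x_c)|\in\R\otimes L$ is injective on it. If $w$ is a
place of $E$ over $p\nmid N$, then $u(x_{\Frob_w})$ defines an element of
$\Z_p^\times\otimes\calo_L$ that is independent of $w$. Its reduction and
its $p$-adic logarithm are the regulators
\[
  \Reg_{\F_p^\times}(u)\in\F_p^\times\otimes\calo_L[1/6N],
  \qquad \Reg_{\Q_p}(u)\in\Q_p\otimes L .
\]
Let $\mfs_p$ be the Shimura class of \cite[Section 3.1]{hv}, with the sign
convention fixed in \eqref{eq:shimura}. The Petersson norm and the
Harris--Venkatesh norm are
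\[
  \norm{f}^2_\R=\int_{X_0(N)}|f|^2\,\frac{dx\,dy}{y},\qquad
  \norm{f}^2_{\F_p^\times}
  =\mfs_p\Big(\Tr^{\Gamma_0(Np)}_{\Gamma_0(p)}f(z)f^*(pz)\Big)
  \quad(p\nmid 6N).
\]

We now define a norm to go with the remaining regulator. Let $\ell\nmid6N$
be prime, and let $h,h'$ be cusp forms of weight $k\geq3$ for $\Gamma_1(N)$
over an $\ell$-adic field. Write $\theta=q\,d/dq$ and $Vh'=h'(q^\ell)$. On
the supersingular residue discs of $X_1(N)$, choose an analytic form $G$ of
weight $2-k$ with $\theta^{k-1}G=h$. The form $Vh'$ is defined on an
annulus at the boundary of each disc. Put
\begin{equation}\label{eq:coleman}
  (h,h')_\ell=\sum_{\text{discs}}\Res\Big(G\cdot Vh'\,\frac{dq}{q}\Big).
\end{equation}
Up to normalization, this is Coleman's $\ell$-adic inner product
\cite{coleman-inner}, in which crystalline Frobenius plays the part that
complex conjugation plays in the Petersson product. Let
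$k_n=1+(\ell-1)\ell^n$, and let $f_n$ and $f_n^*$ be the $T_\ell$-ordinary
parts of the weight $k_n$ forms $fE_{\ell-1}^{\ell^n}$ and
$f^*E_{\ell-1}^{\ell^n}$. With $d_N$ the degree of $X_1(N)\to X_0(N)$,
define the \emph{$\ell$-adic Petersson norm}
\begin{equation}\label{eq:norm}
  \norm{f}^2_{\Q_\ell}=\frac1{d_N}\lim_{n\to\infty}
  \frac{(f_n,f_n^*)_\ell}{k_n-1}\in\Q_\ell\otimes L .
\end{equation}
The existence of the limit is part of our results. The definition
involves neither units nor Galois representations.

\begin{theorem}\label{thm:dihedral}
Let $f$ be a real or imaginary dihedral newform of weight $1$ and level
$N$. There is a unique $u_f\in\calu\otimes\Q$ such that
\begin{enumerate}[(a)]
\item $\norm{f}^2_\R=\Reg_\R(u_f)$ under every embedding $L\to\C$;
\item for some integer $m\geq1$ and every prime $p\nmid6N$,
  \[ m\norm{f}^2_{\F_p^\times}=\Reg_{\F_p^\times}(mu_f); \]
\item for every prime $\ell\nmid6N$,
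  \[ \norm{f}^2_{\Q_\ell}=\Reg_{\Q_\ell}(u_f). \]
\end{enumerate}
\end{theorem}

The compatibility between (b) and (c) needs no hypothesis on $f$.

\begin{theorem}\label{thm:all}
Let $f$ be any newform of weight $1$ and level $N$. There is an integer
$m\geq1$ with the following property. For every prime $\ell\nmid6N$, the
limit \eqref{eq:norm} exists, and there is a unique
$u_{f,\ell}\in m^{-1}(\calu\otimes\Z_\ell)$ such that
\begin{enumerate}[(a)]
\item $\norm{f}^2_{\Q_\ell}=\Reg_{\Q_\ell}(u_{f,\ell})$;
\item $m\norm{f}^2_{\F_p^\times}=\Reg_{\F_p^\times}(mu_{f,\ell})$ in
  $\F_p^\times\otimes\calo_L\otimes\Z_\ell$ for every prime $p\nmid6N$.
\end{enumerate}
Moreover, $u_{f,\ell}$ generates $\calu\otimes\Q_\ell$ over
$L\otimes\Q_\ell$.
\end{theorem}

Here $\rho_f$ may be reducible modulo $\ell$, and $\rho_f(\Frob_\ell)$ may
have equal eigenvalues. When the $\ell$-adic regulator is nonzero, one
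crystalline period determines the $\ell$-primary part of all the
Harris--Venkatesh norms, up to $m$-torsion.

\begin{corollary}\label{cor:formula}
Let $f$ be any newform of weight $1$, and let $0\neq u\in\calu\otimes\Q$.
\begin{enumerate}[(a)]
\item Let $\ell\nmid6N$, and suppose that $u(x_{\Frob_\ell})\neq0$. For
  exotic $f$, this says only that $\rho_f(\Frob_\ell)$ is not scalar. Then
  $\norm{f}^2_{\Q_\ell}$ and $\Reg_{\Q_\ell}(u)$ are invertible in
  $\Q_\ell\otimes L$, and
  \[ u_{f,\ell}=\frac{\norm{f}^2_{\Q_\ell}}{\Reg_{\Q_\ell}(u)}\,u. \]
\item Suppose that the Harris--Venkatesh conjecture holds with $u$, that
  is, $m'\norm{f}^2_{\F_p^\times}=\Reg_{\F_p^\times}(m'u)$ for some
  $m'\geq1$ and all large $p$. Then
  $\norm{f}^2_{\Q_\ell}=\Reg_{\Q_\ell}(u)$ for every $\ell\nmid6N$.
\end{enumerate}
\end{corollary}

\begin{remark}\label{rem:earlier}
For imaginary dihedral $f$, Zhang \cite[Theorem 1]{zhang2} constructs a
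$u_f$ that satisfies Theorem \ref{thm:dihedral}(a) and satisfies (b) for
all large $p$. We use this result, and the new assertion in that case is
(c). The Harris--Venkatesh conjecture was proved for imaginary dihedral
forms in \cite{zhang1}, after partial results of
Darmon--Harris--Rotger--Venkatesh \cite{dhrv} and Lecouturier
\cite{lecouturier}. For real dihedral forms, \cite{dhrv} proves it when
the discriminant is odd and the conductor divides the different, and
further work is announced in \cite{zhang1}. Our proof in the real case is
independent of these papers. The multiplier $m$ is the one allowed in the
Harris--Venkatesh conjecture.
\end{remark}

\begin{remark}
Zhang \cite{zhang-padic} conjectured a formula of the shape (c), and asked
how its unit is related to $u_f$. He outlines a different definition of the
left side, by flat cohomology, and we do not compare it with
\eqref{eq:norm}. Other $\ell$-adic Stark conjectures for $\Ad(\rho_f)$ are
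due to Darmon--Rotger \cite{dr} and Maksoud \cite{maksoud}. The formula of
Rivero--Rotger \cite{rr} for the adjoint $\ell$-adic $L$-function involves
a ratio of regulators, which does not change when the unit is rescaled.
Formula (c) does see the scale.
\end{remark}

The main tool is Theorem \ref{thm:companion}. An ordinary form of weight
$k$ usually has no companion form of weight $2-k$. We show that, for
$k\equiv1\pmod{\ell-1}$, it always has a unique integral companion on the
punctured neighbourhood of the supersingular points, and that this local
companion computes \eqref{eq:coleman}. Its derivative at $k=1$ is a class
in coherent $H^1$, which serves as a derived Hecke operator at $\ell$. A
linear relation among this class and those of Harris--Venkatesh produces a
derivation of a Hecke algebra. We compute the ramification of the
associated Galois deformation, and class field theory then gives the same
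relation among regulators (Theorem \ref{thm:reciprocity}). For real
dihedral forms, indefinite theta series identify the resulting unit
(Proposition \ref{prop:real}).

Several of these ideas have a history. The link between companion forms
and cup products with Frobenius is due to Gross \cite{gross} and
Coleman--Voloch \cite{cv}. The link between derived Hecke operators at tame
primes and Galois deformations is due to Venkatesh \cite{venkatesh}; see
also \cite{hv}. Our control of ramification at $\ell$ adapts the doubling
argument of Wiese \cite{wiese} and Calegari--Geraghty \cite{cg}. The theta
series are close to those of Zwegers \cite{zwegers} and Charollois--Li
\cite{cl}.

The statement that one would most like to have is the following.

\begin{conj}\label{conj:all}
Theorem \ref{thm:dihedral} holds for every newform of weight $1$.
\end{conj}

We do not prove this for any exotic form. What is missing is that the
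elements $u_{f,\ell}$ come from a single element of $\calu\otimes\Q$ with
the correct archimedean regulator. By Corollary \ref{cor:formula}(b),
Conjecture \ref{conj:all} is no stronger than Zhang's conjecture.

\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\section{A formula for Coleman's inner product}
\label{sec:coleman}

\subsection{Forms near the supersingular points}
\label{subsec:forms}
Fix $\ell\nmid6N$. Let $\calo$ be the ring of integers of a sufficiently
large finite extension of $\Q_\ell$, with uniformizer $\lambda$. Fix
$n\geq1$ and put $R=\calo/\ell^n$. A bar over an $\calo$-module denotes its
reduction modulo $\ell^n$.

Let $X$ be the model of $X_1(N)$ over $\calo$ on which the cusp $\infty$ is
rational, and let $C$ be its divisor of cusps. Note that $N\geq5$. We
identify $\omega^2(-C)$ with $\Omega^1$ by $h\mapsto h\,dq/q$. The zero
locus $Z$ of $E_{\ell-1}$ meets each supersingular residue disc once; let
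$s$ be a local equation for it. For $j\in\Z$, we use three modules of
sections of $\omega^j(-C)$:
\begin{itemize}
\item $M_j$, the sections over the $\ell$-adic completion of
  $X\smallsetminus Z$, which are the $\ell$-adic cusp forms of weight $j$;
\item $B_j^+\cong\prod\calo[[s]]$, the sections over the completion of $X$
  at the supersingular points;
\item $B_j\cong\prod\calo((s))^\wedge$, the $\ell$-adic completion of
  $B_j^+[1/s]$.
\end{itemize}
The following facts are standard; see \cite{katz,gross,hida}.
\begin{enumerate}[(i)]
\item There is an exact sequence
\[
  0\to H^0(X_R,\omega(-C))\to\ov M_1\oplus\ov B_1^+\to\ov B_1
  \to H^1(X_R,\omega(-C))\to0 .
\]
The sum of residues $\Res:B_2\to\calo$ vanishes on $M_2+B_2^+$. The Serre
pairing of the class of $z\in\ov B_1$ with a form $h$ of weight $1$ is
$\Res(zh)$.

\item The operators $\dia d$ and $T_r$, for $r\nmid N\ell$, act compatibly
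on all these modules. The canonical lift of Frobenius gives operators $V$
and $U$ on $M_j\subset B_j$ that commute with them. The operator $V$ is
multiplicative, and
\[
  UV=1,\qquad U(z\,Vz')=U(z)z',\qquad \Res\circ\, U=\Res .
\]
In weight $j$ we have $T_\ell=U+\ell^{j-1}\dia\ell V$. In weight $1$ this
operator preserves $B_1^+$, because $\ell T_\ell$ does and $B_1/B_1^+$ is
torsion-free.

\item If $j\equiv j'\pmod{(\ell-1)\ell^n}$, then multiplication by a power
of $E_{\ell-1}$ identifies $\ov M_j\subset\ov B_j$ with
$\ov M_{j'}\subset\ov B_{j'}$. This respects $q$-expansions and the
operators $\dia d,T_r,U,V$. We make these identifications without comment.

\item The $U$-ordinary summand $M_j^\ord$ is free of finite rank. For
$k\geq3$, let $S_k^\ord$ be the $T_\ell$-ordinary summand of
$H^0(X,\omega^k(-C))$. On it there are operators $\alpha,\beta$ with
$\alpha$ invertible, $\alpha+\beta=T_\ell$, and
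$\alpha\beta=\ell^{k-1}\dia\ell$. By Hida's control theorem,
$h\mapsto h^\circ=h-V\beta h$ is an isomorphism $S_k^\ord\to M_k^\ord$. It
carries $\alpha$ to $U$.
\end{enumerate}

By (ii), $H^0=H^0(X_R,\omega(-C))$ is stable under
$T_\ell=U+\dia\ell V$. Hence $U$ maps the finite module $H^0+VH^0$ onto
itself, and
\begin{equation}\label{eq:ordinary}
  H^0+VH^0\subset\ov M_1^\ord .
\end{equation}

\begin{lemma}\label{lem:finite}
\begin{enumerate}[(a)]
\item If $j\equiv1\pmod{\ell-1}$, then $\ov B_j$ has no nonzero finite
  $V$-stable submodule.
\item The module $\ov B_1/\ov B_1^+$ has no nonzero finite
  $T_\ell$-stable submodule.
\end{enumerate}
\end{lemma}

\begin{proof}
By passing to $\lambda$-torsion, we may work modulo $\lambda$. For
$0\neq z\in B_j/\lambda$, let $\ord(z)$ be its least order of vanishing at
a supersingular point. Modulo $\lambda$, the operator $V$ is Frobenius
followed by division by the $j$-th power of the Hasse invariant, which has
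simple zeros. Thus
\[ \ord(Vz)=\ell\,\ord(z)-j . \]
The only fixed point of $x\mapsto\ell x-j$ is $j/(\ell-1)$, which is not an
integer in case (a). So $\ord(V^iz)$ is unbounded, and (a) follows.

Now let $j=1$ and $\ord(z)=-a<0$. Write $z=z'\,V(s^{-a})$ with $z'$
regular. Then $Uz=s^{-a}(T_\ell z'-\dia\ell Vz')$ has order at least
$-a-1$, while $Vz$ has order $-\ell a-1$. Hence
$\ord(T_\ell z)=-\ell a-1<\ord(z)$, and (b) follows.
\end{proof}

\subsection{Local companion forms}
Let $k>1$ and $k\equiv1\pmod{\ell-1}$, so that $k$ is odd. Let $\calr_j$ be
the space of analytic sections of $\omega^j$ on the union of annuli
$r_0\leq|E_{\ell-1}|<1$, for some $r_0<1$. The operator $V$ acts on it. The
bounded sections in $\calr_j$ lie in $B_j[1/\ell]$, compatibly with $V$,
products, and residues. Write $|z|_r$ for the supremum norm on
$|E_{\ell-1}|=r$. For $r$ near $1$, the theory of the canonical subgroup
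\cite[Chapter 3]{katz} gives
\begin{equation}\label{eq:contract}
  |Vz|_r\leq r^{k-2}|z|_{r^\ell}\qquad(z\in\calr_{2-k}).
\end{equation}

By Bol's identity, $\theta^{k-1}$ is a differential operator
$\omega^{2-k}\to\omega^k$. We have
$\theta^{k-1}V=\ell^{k-1}V\theta^{k-1}$, and integration by parts gives
\begin{equation}\label{eq:parts}
  \Res(z\,\theta^{k-1}z')=\Res(z'\,\theta^{k-1}z)
  \qquad(z,z'\in\calr_{2-k}).
\end{equation}
The operator $\theta^{k-1}$ is surjective on sections over a supersingular
disc, since the Gauss--Manin connection is trivial there. It follows that
$Vh'$ in \eqref{eq:coleman} lies in $\theta^{k-1}\calr_{2-k}$. By
\eqref{eq:parts}, $(h,h')_\ell$ is independent of the choice of $G$.

Coleman \cite[Proposition 4.3 and Theorem 5.4]{coleman-classical} shows
that $\theta^{k-1}$ maps overconvergent forms of weight $2-k$ to
overconvergent forms of weight $k$, with finite-dimensional cokernel. Since
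$UV=1$, the operator $1-VU$ vanishes on this cokernel. So, for
$y=\sum y_iq^i\in M_k^\ord$, the form
\[
  \theta^{1-k}(1-VU)y=\sum_{\ell\nmid i}i^{1-k}y_iq^i\in M_{2-k}
\]
is overconvergent. A companion of $y$ would be a solution of the next
equation in $M_{2-k}$. We solve it in $B_{2-k}$.

\begin{theorem}\label{thm:companion}
There is a unique $\calo$-linear map $M_k^\ord\to B_{2-k}$, written
$y\mapsto y^\natural$, such that
\begin{equation}\label{eq:companion}
  y^\natural-V\big(\dia\ell U^{-1}y\big)^\natural=\theta^{1-k}(1-VU)y .
\end{equation}
It commutes with the diamond operators, and
\begin{equation}\label{eq:equivariance}
  T_r(y^\natural)=r^{1-k}(T_ry)^\natural,\qquad
  U(y^\natural)=\big(\dia\ell U^{-1}y\big)^\natural .
\end{equation}
For $h,h'\in S_k^\ord$, we have $(h',h)_\ell\in\calo$ and
\begin{equation}\label{eq:product}
  (h',h)_\ell\equiv-\Res\big((U^{-1}h^\circ)^\natural\cdot h'^\circ\big)
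  \pmod{\ell^{k-1}} .
\end{equation}
\end{theorem}

\begin{proof}
If a linear map satisfies \eqref{eq:companion} with right side $0$, then
its image is $V$-stable. By Lemma \ref{lem:finite}(a), applied for every
$n$, such a map vanishes. This proves uniqueness, and also the assertions
about $\dia d$ and $T_r$. The formula for $U$ follows by applying $U$ to
\eqref{eq:companion}.

A solution with values in $B_{2-k}[1/\ell]$ is automatically integral.
Otherwise a suitable multiple of it would reduce modulo $\lambda$ to a
nonzero solution of the homogeneous equation. Since the equation is linear,
we may also enlarge $\calo$. So for existence it suffices to treat
$y=h^\circ$, where $h$ is an eigenvector of $T_\ell$ and $\dia\ell$. Then
$\alpha,\beta$ are scalars, and $\dia\ell U^{-1}$ acts on $y$ by the unit
$\gamma=\ell^{1-k}\beta$. Let $w$ be the right side of
\eqref{eq:companion}. We must solve $(1-\gamma V)z=w$ in $B_{2-k}[1/\ell]$.

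Suppose that $z\in\calr_{2-k}$ and that $w'=(1-\gamma V)z$ is bounded. By
\eqref{eq:contract}, $|z|_r\leq\max(|w'|_r,|z|_{r^\ell})$ for $r$ near $1$.
Iterating this shows that $z$ is bounded. There are two consequences.
First, $1-\gamma V$ is injective on $\calr_{2-k}$, by Lemma
\ref{lem:finite}(a). Second, since $w$ is overconvergent, it is enough to
solve the equation in $\calr_{2-k}$.

Choose $G$ on the supersingular discs with $\theta^{k-1}G=h$, and put
$z_0=G-\alpha\ell^{1-k}VG$. Then
\[
  \theta^{k-1}(1-\gamma V)z_0=(1-\beta V)(1-\alpha V)h=\theta^{k-1}w .
\]
The kernel of $\theta^{k-1}$ on $\calr_{2-k}$ is finite-dimensional and
$V$-stable, so $1-\gamma V$ is bijective on it. Hence there is a solution
$y^\natural=z_0+z_1$ with $\theta^{k-1}z_1=0$.

Let $h'$ be a second eigenvector, with corresponding $\beta'$ and $G'$. By
\eqref{eq:parts}, $\Res(z_1h'^\circ)=0$. Also
$\Res(VG\cdot Vh')=\Res(Gh')=0$, since $Gh'$ is analytic on the discs.
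Finally, \eqref{eq:parts} gives
$\ell^{1-k}\Res(VG\cdot h')=\Res(G'\cdot Vh)$. Therefore
\[
  \Res(y^\natural h'^\circ)
  =\Res\big((G-\alpha\ell^{1-k}VG)(h'-\beta'Vh')\big)
  =-\beta'(h,h')_\ell-\alpha(h',h)_\ell .
\]
By bilinearity, for all $h,h'\in S_k^\ord$,
\[
  -\Res\big((U^{-1}h^\circ)^\natural h'^\circ\big)
  =(h',h)_\ell+(\alpha^{-1}h,\beta h')_\ell .
\]
The left side is integral, and the operator $\beta$ is divisible by
$\ell^{k-1}$. Taking $h,h'$ for which $|(h',h)_\ell|$ is maximal shows that
the pairing is integral. Then \eqref{eq:product} follows.
\end{proof}

\subsection{Weight one}
From now on $k=k_n=1+(\ell-1)\ell^n$. By (iii), $\natural$ reduces to a map
$\ov M_1^\ord\to\ov B_1$, and the factor $\theta^{1-k}$ disappears from
\eqref{eq:companion}. Fix an embedding $\calo_L\to\calo$. Write
$g=f^*=\sum b_iq^i$, and let $\chi$ be the character of $g$. Then
$Ug=b_\ell g-\chi(\ell)Vg$. The coefficients of $q$ and $q^\ell$ show that
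$g$ and $Vg$ are linearly independent over $R$, and hence so are $g$ and
$Ug$.

\begin{proposition}\label{prop:one}
\begin{enumerate}[(a)]
\item In $\ov B_1$ we have $g^\natural=g-b_\ell Vg$.
\item For every $y\in\ov M_1^\ord$, we have
  $U(y^\natural)\equiv Uy\pmod{\ov B_1^+}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) On $Rg\oplus RVg$, the operator $\dia\ell U^{-1}$ sends $g$ to
$\chi(\ell)Vg$ and sends $Vg$ to $b_\ell Vg-g$. It follows that the linear
map $g\mapsto g-b_\ell Vg$, $Vg\mapsto-Vg$ satisfies \eqref{eq:companion}.
By Lemma \ref{lem:finite}(a), it agrees with $\natural$.

(b) Put $A(y)=U(y-y^\natural)$. By \eqref{eq:equivariance}, equation
\eqref{eq:companion} reads $(1-VU)(y-y^\natural)=0$. Thus
$y-y^\natural=VA(y)$. Using \eqref{eq:equivariance} again,
\[
  A\big(Uy+\dia\ell U^{-1}y\big)=(U^2+\dia\ell)(y-y^\natural)
  =(U+\dia\ell V)A(y)=T_\ell A(y).
\]
So the image of $A$ is finite and $T_\ell$-stable. It lies in $\ov B_1^+$
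by Lemma \ref{lem:finite}(b).
\end{proof}

\section{A reciprocity law for Stark units}
\label{sec:reciprocity}

Let $\rho=\rho_g$, the dual of $\rho_f$. Every linear form on
$\Ad(\rho_f)$ is of the form $x_\sigma\mapsto\tr\rho(y\sigma^{-1})$ for
some $y\in L[G_\Q]$ with $\tr\rho(y)=0$. Fix a non-torsion $u_0\in\calu$.
After multiplying it by a positive integer, we may write
\begin{equation}\label{eq:unit}
  u_0(x_\sigma)=\sum_i\varepsilon_i\otimes\tr\rho(y_i\sigma^{-1}),
  \qquad y_i\in\calo_L[G_\Q],\quad\tr\rho(y_i)=0,
\end{equation}
where each $\varepsilon_i\in\calo_E^\times$ is congruent to $1$ modulo
every prime over $N$.

Call a prime $v$ \emph{admissible of level $n$} if $v=\ell$, or if
$v\nmid N$ and $v\equiv1\pmod{\ell^n}$. Primes of the second kind are
called \emph{tame} and are denoted by $p$. Let
$\lg_v:\Z_v^\times\to\Z/\ell^n$ be the $\ell$-adic logarithm if $v=\ell$,
and any surjective homomorphism if $v$ is tame. Define elements of $R$ by
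\[
  r_v=\lg_v u_0(x_{\Frob_v}),\qquad
  \nu_p=d_N\lg_p\norm{f}^2_{\F_p^\times},\qquad
  \nu_\ell=\frac{(f_n,f_n^*)_\ell}{k-1}.
\]
We show in Section \ref{subsec:classes} that the last quotient is integral.

\begin{theorem}\label{thm:reciprocity}
There is an integer $m_0\geq1$, independent of $\ell$ and $n$, with the
following property. Let $\Sigma$ be a set of at most two admissible primes
of level $n$, and let $c_v\in R$ for $v\in\Sigma$. If $\sum c_v\nu_v=0$,
then $m_0\sum c_vr_v=0$.
\end{theorem}

\subsection{The Shimura class}
Let $p$ be tame, and let $\pi:X'\to X$ be the curve of level
$\Gamma_1(N)\cap\Gamma_0(p)$. The cover $X_1(Np)\to X'$ is an \'etale
torsor under the diamond operators $\dia d_p$, for $d\in\F_p^\times$. Take
either of the divisors $Z$ and $C$. Cover $X_1(Np)_R$ by two affine pieces:
the complement of the preimage of this divisor, and the completion along
that preimage. On the two pieces there are functions $\Lambda$ and
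$\Lambda^+$ to which $\dia d_p$ adds $\lg_pd$. The difference
$\Lambda-\Lambda^+$ descends to $X'$ and represents the Shimura class in
$H^1(X'_R,\calo_{X'})$, whichever divisor is used. Thus, for
$H\in S_2(\Gamma_0(Np),\calo)$,
\begin{equation}\label{eq:shimura}
  d_N\lg_p\mfs_p\Big(\Tr^{\Gamma_0(Np)}_{\Gamma_0(p)}H\Big)
  =\Res_{X'}\big((\Lambda-\Lambda^+)H\big).
\end{equation}
The sign of $\mfs_p$ is a matter of convention, and \eqref{eq:shimura}
fixes it. Write $V_pg=g(q^p)$.

\begin{lemma}\label{lem:shimura}
Let $a,b\in R$ and $y=ag+bV_pg$. Let $F,F^+$ be sections of $\omega(-C)$ on
the two pieces, to each of which $\dia d_p$ adds $\lg_p(d)\,y$. Then
$F-F^+$ descends to $X'$, and $\Res_{X'}((F-F^+)f)=b\nu_p$.
\end{lemma}

\begin{proof}
The sections $F-\Lambda y$ and $F^+-\Lambda^+y$ descend to the two pieces
of $X'$, so they contribute no residue. Apply \eqref{eq:shimura} to $H=fy$.
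The trace of $fg$ is a cusp form of weight $2$ and level $1$, so it is
zero.
\end{proof}

\subsection{Hecke operators and Galois representations}
Let $\calh$ be the polynomial ring over $\calo$ in the $T_r$ with
$r\nmid N\ell$ and $r\notin\Sigma$. Let $I\subset\calh$ be the annihilator
of $g$. Let $t\mapsto t^\iota$ be the automorphism of $\calh$ given by
$T_r\mapsto r^{1-k}T_r$. It is the identity modulo $\ell^n$.

\begin{lemma}\label{lem:projector}
There are an integer $m_1\geq1$, depending only on $f$, and an element
$P\in\calh$ such that $Pg=m_1g$, $PH^0(X_R,\omega(-C))\subset Rg$, and $P$
kills every class in $H^1(X_R,\omega(-C))$ that is orthogonal to $f$.
\end{lemma}

\begin{proof}
By strong multiplicity one, some polynomial over $L$ in the $T_r$ acts on
$M_1(\Gamma_1(N))$ as the projector onto $Lg$. We may avoid any finite set
of primes $r$. The Serre transpose of $T_r$ is $\dia r^{-1}T_r$. So in
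characteristic $0$, the same polynomial acts on $H^1(\omega(-C))$ as the
transpose of the projector onto $Lf$. The cohomology groups over
$\calo_L[1/N]$ are finitely generated. Clear denominators, and multiply by
the exponent of the torsion in $H^1$. By the universal coefficient
sequence, the resulting polynomial has the required properties over every
$R$ in which its primes $r$ are invertible. Choose four such polynomials,
with disjoint sets of primes and with the same $m_1$. One of them avoids
$\Sigma\cup\{\ell\}$.
\end{proof}

Put $k'=2-k+(\ell-1)\ell^{2n}$. Let $\T$ be the image of $\calh$ in the
endomorphisms of
\[
  \calo g\ \oplus\ M_k^\ord\ \oplus\ (M_k^\ord)^\iota\ \oplus\ M_{k'}^\ord
  \ \oplus\bigoplus_{p\in\Sigma\smallsetminus\{\ell\}}M_k^\ord(Np).
\]
Here $t$ acts on the third summand as $t^\iota$, and $(Np)$ indicates tame
level $\Gamma_1(Np)$. By (iii), $\T$ also acts on $\ov M_1^\ord$,
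$\ov M_1^\ord(Np)$, and $M_{2-k}^\ord/\ell^{2n}$. We write $I$ for the
image of $I$ as well, so that $\T=\calo\oplus I$.

The algebra $\T$ is reduced and finite over $\calo$. Its points are
classical eigensystems or cyclotomic twists of them. By Chebotarev's
theorem there is therefore a continuous function $T:G_\Q\to\T$ with
$T(\Frob_r)=T_r$. It is the trace of a representation into
$\GL_2(\T\otimes\ov\Q_\ell)$ that is unramified outside $N$, $\ell$, and
$\Sigma$. We have $T\equiv\tr\rho\pmod I$. Extend $T$ linearly to
$\calo[G_\Q]$. Let $\kappa_v:G_\Q\to\Z_v^\times$ be the cyclotomic
character.

\begin{lemma}\label{lem:local}
Let $\sigma\in G_\Q$. In a decomposition group at $v$, let $\tau$ be an
element of inertia, and let $\phi$ be a Frobenius element with
$\kappa_v(\phi)=1$.
\begin{enumerate}[(a)]
\item If $v=\ell$, then on ordinary cusp forms of weight at least $3$ and
any tame level,
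\[ U\,T\big(\sigma\phi(\tau-1)\big)=\dia\ell\,T\big(\sigma(\tau-1)\big). \]
\item If $v=p$ is tame, put $\dia\tau=\dia{\kappa_p(\tau)}_p$. Then on
$M_k^\ord(Np)$,
\begin{align*}
  T\big(\sigma(\tau-1)^2\big)
    &=(\dia\tau-1)\,T\big(\sigma(\tau-1)\big),\\
  U_pT\big(\sigma(\tau^p-1)\big)-\big(T(\phi)-U_p\big)T\big(\sigma(\tau-1)\big)
    &=(\dia\tau-1)\big(U_pT(\sigma)-T(\sigma\phi)\big).
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
We may work in the isotypic component of one newform, and let Galois
elements act in its representation.

(a) By \cite{wiles}, the local representation has an unramified quotient of
rank one on which $\phi$ acts by $U$. The image of $\tau-1$ lies in the
kernel of this quotient. On that kernel $\phi$ acts by $\dia\ell U^{-1}$.

(b) By local--global compatibility \cite{carayol}, there are three cases.
If the newform has level prime to $p$, all terms vanish. If it is Steinberg
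at $p$, then $\dia\tau=1$, $(\tau-1)^2=0$, and $T(\phi)=(1+p)U_p$, so both
sides of both identities vanish. Otherwise the local representation is the
sum of an unramified character, with value $U_p$ at $\phi$, and a character
with value $\dia\tau$ at $\tau$. Let $\Pi$ be the projector onto the second
summand. Then $\tau^p-1=\tau-1=(\dia\tau-1)\Pi$ and
$U_p-\phi=(2U_p-T(\phi))\Pi$, and the identities follow.
\end{proof}

\subsection{The derived Hecke classes}
\label{subsec:classes}
For each $v\in\Sigma$ we construct an element $z_v\in\ov B_1$ and an
$\calh$-linear map $\Delta_v:I\to\ov M_1^\ord$, which factors through the
image of $I$ in $\T$, such that
\begin{equation}\label{eq:classes}
  \Res(z_vf)=\nu_v,\qquad tz_v\equiv\Delta_v(t)\pmod{\ov B_1^+}
  \quad(t\in I).
\end{equation}

\emph{The class at a tame prime $p$.} Use the divisor $Z$ to define
$\Lambda$ and $\Lambda^+$. Let $g_\Lambda\in\ov M_1^\ord(Np)$ be the
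ordinary part of $\Lambda g$. By \eqref{eq:ordinary}, $\dia d_p$ adds
$\lg_p(d)\,g$ to it. With $\phi$ as in Lemma \ref{lem:local}, put
\[
  F=(2U_p-T(\phi))g_\Lambda,\qquad F^+=\Lambda^+(2U_p-b_p)g .
\]
To both sections, $\dia d_p$ adds $\lg_p(d)$ times
$(2U_p-b_p)g=b_pg-2\chi(p)V_pg$. In particular $tF$ and $tF^+$ descend to
$X'$ for $t\in I$. By Lemma \ref{lem:shimura}, \eqref{eq:classes} holds
with
\[
  z_p=-\frac{\pi_*(F-F^+)}{2\chi(p)},\qquad
  \Delta_p(t)=-\frac{\pi_*(tF)}{2\chi(p)} .
\]

Let $\tau$ lie in inertia at $p$. The first identity of Lemma
\ref{lem:local}(b) shows that $T(\sigma(\tau-1)^2)$ kills $g_\Lambda$ for
every $\sigma$. Since $p=1$ in $R$, it follows that $T(\sigma(\tau^p-1))$
and $T(\sigma(\tau-1))$ agree on $g_\Lambda$. The second identity now gives
\[
  T\big(\sigma(\tau-1)\big)F
  =\lg_p\kappa_p(\tau)\,\big(\tr\rho(\sigma)\,U_pg-\tr\rho(\sigma\phi)\,g\big).
\]
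As $\pi_*g=(p+1)g=2g$, we obtain, for $y\in\calo[G_\Q]$ with
$\tr\rho(y)=0$,
\begin{equation}\label{eq:tame}
  \Delta_p\big(T(y(\tau-1))\big)
  =\chi(p)^{-1}\lg_p\kappa_p(\tau)\,\tr\rho(y\phi)\,g .
\end{equation}

\emph{The class at $\ell$.} Let $\tilde f=(f_n)^\circ$ and
$\tilde g=(f_n^*)^\circ$ in $M_k^\ord$. In weight $k$ we have
$T_\ell\equiv U\pmod{\ell^{k-1}}$, so these forms reduce to $f$ and $g$ in
$\ov M_1^\ord$. Choose $g'\in M_{2-k}^\ord$ that reduces to $g-b_\ell Vg$.
By Proposition \ref{prop:one}(a), $\tilde g^\natural-g'$ is divisible by
$k-1$ in $B_{2-k}$. Put
\[
  z_\ell=-\chi(\ell)^{-1}U\Big(\frac{\tilde g^\natural-g'}{k-1}\Big),\qquad
  \Delta_\ell(t)=-\chi(\ell)^{-1}
  U\Big(\frac{t^\iota\tilde g}{k-1}-\frac{tg'}{k-1}\Big).
\]
For $t\in I$, both $t^\iota\tilde g$ and $tg'$ are divisible by $k-1$. Each
quotient is formed in its own weight and then reduced modulo $\ell^n$.

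Since $Ug'\cdot\tilde f\in M_2$ has no residue, \eqref{eq:equivariance}
gives
\[
  \Res(z_\ell f)
  =-\frac{\Res\big((U^{-1}\tilde g)^\natural\tilde f\big)}{k-1}.
\]
By \eqref{eq:product} and the inequality $k-1\geq2n$, it follows that
$\nu_\ell$ is integral and equals $\Res(z_\ell f)$ in $R$. Next,
$t(\tilde g^\natural)=(t^\iota\tilde g)^\natural$ by
\eqref{eq:equivariance}. Proposition \ref{prop:one}(b), applied to
$y=t^\iota\tilde g/(k-1)$, gives the second half of \eqref{eq:classes}.

\subsection{The reciprocity law}

\begin{proof}[Proof of Theorem \ref{thm:reciprocity}]
Put $c_\ell=0$ if $\ell\notin\Sigma$.

\emph{Step 1: a derivation.} The class of $\sum c_vz_v$ is orthogonal to
$f$. By Lemma \ref{lem:projector} and (i), there is an $h\in\ov M_1$ with
$P\sum c_vz_v\equiv h\pmod{\ov B_1^+}$. By \eqref{eq:classes}, for
$t\in I$,
\[
  \Delta(t):=P\sum_vc_v\Delta_v(t)-th\ \in\
  \ov M_1\cap\ov B_1^+=H^0(X_R,\omega(-C)).
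\]
By \eqref{eq:ordinary}, $\Delta$ does not change when we replace $h$ by its
ordinary part, and we do so. Then $\Delta$ is a $\T$-linear map on
$I\subset\T$. Define $D:I\to R$ by $P\Delta(t)=D(t)g$. Since $Ig=0$, we
have $D(I^2)=0$.

\emph{Step 2: its ramification.} Let $v\in\Sigma\cup\{\ell\}$, and take
$\tau,\phi$ as in Lemma \ref{lem:local}, in any decomposition group at $v$.
We claim that, whenever $\tr\rho(y)=0$,
\begin{equation}\label{eq:inertia}
  D\big(T(y(\tau-1))\big)
  =m_1^2c_v\,\chi(v)^{-1}\lg_v\kappa_v(\tau)\,\tr\rho(y\phi).
\end{equation}
If $v=p$ is tame, then $T(y(\tau-1))$ vanishes on all summands of level
prime to $p$. So only $\Delta_p$ contributes, and the claim is
\eqref{eq:tame}.

Let $v=\ell$, and write $t_\sigma=T(\sigma(\tau-1))$. On the twisted
summand, $T(\sigma)$ acts as $\kappa_\ell(\sigma)^{1-k}T(\sigma)$ does on
$M_k^\ord$. Hence
\[
  \frac{t_\sigma^\iota\tilde g}{k-1}\equiv\frac{t_\sigma\tilde g}{k-1}
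  -\lg_\ell\kappa_\ell(\tau)\,\tr\rho(\sigma)\,g\pmod{\ell^n}.
\]
Put $a=m_1^2c_\ell\,\chi(\ell)^{-1}\lg_\ell\kappa_\ell(\tau)$ and
\[
  Y_\sigma=D(t_\sigma)\,g-a\tr\rho(\sigma)\,Ug .
\]
Then $Y_\sigma$ is the expression $P\Delta(t_\sigma)$ with
$t_\sigma^\iota\tilde g$ replaced by $t_\sigma\tilde g$. Each of its terms
arises by applying $t_\sigma$ to an untwisted ordinary form, and then
applying operations that commute with $U$ and $\dia\ell$. So Lemma
\ref{lem:local}(a) gives $UY_{\sigma\phi}=\chi(\ell)Y_\sigma$. Use
$U^2g=b_\ell Ug-\chi(\ell)g$, and compare coefficients of $g$ in the basis
$g,Ug$. This gives $D(t_\sigma)=a\tr\rho(\sigma\phi)$, which implies
\eqref{eq:inertia}.

\emph{Step 3: abelian characters.} Choose $e_1,\dots,e_4\in G_\Q$ whose
images under $\rho$ form a basis of the matrix algebra. Then
$\delta=\det(\tr\rho(e_ie_j))$ is a nonzero element of $\calo_L$. Let
$x,x'\in\calo[G_\Q]$ satisfy $\rho(x)=\rho(x')=0$. Any five $2\times2$
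matrices are linearly dependent. So the matrix $(T(ab))$, with
$a\in\{x,e_1,\dots,e_4\}$ and $b\in\{x',e_1,\dots,e_4\}$, has determinant
zero. Its first row and first column lie in $I$. Expanding the determinant
gives $\delta\,T(xx')\in I^2$. Therefore, for each $y\in\calo[G_\Q]$,
\[
  \psi_y(\gamma)=\delta\,D\big(T(y(\gamma-1))\big)
\]
is a continuous homomorphism $G_E\to R$. It is unramified outside $N$,
$\ell$, and $\Sigma$.

\emph{Step 4: Artin reciprocity.} With the notation of \eqref{eq:unit},
\[
  \sum_i\sum_w\psi_{y_i}\big(\mathrm{rec}_w(\varepsilon_i)\big)=0,
\]
where $w$ runs over the places of $E$. Archimedean and unramified places
contribute nothing. Neither does a place over a prime $r\mid N$, since
there $\varepsilon_i$ lies in a pro-$r$ group. If $w$ lies over
$v\in\Sigma\cup\{\ell\}$, then $\mathrm{rec}_w(\varepsilon_i)$ lies in
inertia, and its cyclotomic character is
$\rmn_{E_w/\Q_v}(\varepsilon_i)^{-1}$. By the Cayley--Hamilton theorem,
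$\chi(v)^{-1}\tr\rho(y_i\phi)=-\tr\rho(y_i\phi^{-1})$. So by
\eqref{eq:inertia} and \eqref{eq:unit}, the place $w$ contributes
\[
  \delta m_1^2c_v\lg_v\rmn_{E_w/\Q_v}\big(u_0(x_{\Frob_w})\big)
  =\delta m_1^2c_v\,[E_w:\Q_v]\,r_v .
\]
Summing over $w$ proves the theorem, with
$m_0=|\rmn_{L/\Q}\delta|\,m_1^2\,[E:\Q]$.
\end{proof}

\section{Stark units for real quadratic fields}
\label{sec:real}

Let $f$ be real dihedral, and fix an embedding $L\to\C$. Then
$g=\sum\psi(\mfa)q^{\rmn\mfa}$ for a ray class character $\psi$, of
conductor $\mff$, of a real quadratic field $K\subset\R$. If $D_K$ is the
discriminant of $K$, then $N=D_K\rmn\mff$. Write $\alpha\mapsto\alpha'$ for
the conjugation of $K$. Since $\rho$ is odd, after conjugating $\psi$ we
may assume that $\psi((\alpha))=\psi_\mff(\alpha)\sgn(\alpha)$, with
$\psi_\mff$ a character modulo $\mff$. Take $E$ to be the narrow ray class
field of $K$ modulo $N$. Fix a totally positive unit $\varepsilon>1$ with
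$\varepsilon\equiv1\pmod N$. Let $e$ be the index of $\varepsilon^\Z$ in
the group of units of norm $1$.

\begin{proposition}\label{prop:real}
There is a number $\call\in\ov\Z[1/6N]$ with the following properties.
\begin{enumerate}[(a)]
\item $e\,d_N\norm{f}^2_\R=2\call\log\varepsilon$.
\item Let $\ell\nmid6N$, and let $p\equiv1\pmod{\ell^n}$ be a sufficiently
  large prime. Suppose that $\Frob_w=c$ for a place $w$ of $E$ over $p$.
  Then $e\,\nu_p\equiv2\call\lg_p(\varepsilon\bmod w)\pmod{\ell^n}$.
\end{enumerate}
\end{proposition}

\subsection{Indefinite theta series}
Choose integral ideals $\mfb_j$, prime to $N$, that represent the narrow
class group. Let $\calv$ be the disjoint union of the quadratic spaces
$(K,Q)$ with $Q(\alpha)=\alpha\alpha'/\rmn\mfb_j$. On the $j$-th space put
\[
  \xi_t(\alpha)=\frac{\exp(t)\alpha-\exp(-t)\alpha'}{\sqrt{\rmn\mfb_j}},
  \qquad
  \eta_t(\alpha)=\frac{\exp(t)\alpha+\exp(-t)\alpha'}{\sqrt{\rmn\mfb_j}}
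  \qquad(t\in\R),
\]
so that $4Q=\eta_t^2-\xi_t^2$. For an integral ideal $\mfc$, let
$\cals(\mfc)$ be the space of functions on $\calv$ whose $j$-th component
is a function on the discriminant group $(\mfb_j\mfc)^\vee/\mfb_j\mfc$. The
group $\SL_2(\Z)$ acts on it by the Weil representation
$\varphi\mapsto\varphi|\gamma$, which is defined over
$\ov\Z[1/D_K\rmn\mfc]$. Let $\gamma\in\Gamma_0(D_K\rmn\mfc)$ have upper
left entry $a\equiv1\pmod{D_K}$. The classical transformation law is
\begin{equation}\label{eq:weil}
  1_{\alpha+\mfb_j\mfc}\,|\,\gamma=1_{a\alpha+\mfb_j\mfc}
  \qquad(\alpha\in\mfb_j).
\end{equation}

For $z=x+iy$ in the upper half plane, define sums over $\calv$ by
\begin{align*}
  \vartheta_{s,t}(\varphi)&=\tfrac12\sum\varphi\cdot(\sgn\xi_t-\sgn\xi_s)\,q^Q,\\
  \caln_t(\varphi)&=\tfrac12\sum\varphi\cdot
     \big(\erf(\sqrt{\pi y}\,\xi_t)-\sgn\xi_t\big)\,q^Q,\\
  \Theta_t(\varphi)&=\sum\varphi\cdot\xi_t\exp(-\pi y\xi_t^2)\,q^Q .
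\end{align*}
Only positive exponents occur in $\vartheta_{s,t}$, and
$\partial\caln_t/\partial\ov z=\frac i4y^{-1/2}\Theta_t$. Call a linear map
$\varphi\mapsto A(\varphi)$ \emph{modular} if
$A(\varphi)|_1\gamma=A(\varphi|\gamma)$ for all $\gamma\in\SL_2(\Z)$. We
use two known results.
\begin{itemize}
\item (Zwegers \cite[Chapter 2]{zwegers}.) The map
  $\vartheta_{s,t}+\caln_t-\caln_s$ is modular.
\item (Li--Schwagenscheidt \cite[Theorem 1.1]{ls}.) For each $M\geq1$
  there are series $\mu_h\in\frac1{192}\Z((q^{1/4M}))$, indexed by
  $h\in\Z/2M$, such that the functions
  \[
    \mu_h+\tfrac12\sum_{r\equiv h\ (2M)}
    \Big(\erf\big(r\sqrt{\pi y/M}\big)-\sgn r\Big)q^{-r^2/4M}
  \]
  are the components of a harmonic Maass form of weight $1/2$ for the Weil
  representation of the lattice $(\Z,-Mx^2)$. This is one half of the form
  in their theorem.
\end{itemize}
The lattice $\mfb_j\mfc$ contains the orthogonal sum of a lattice in $\Q$
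and a lattice in $\Q\sqrt{D_K}$. Multiply the unary theta series of the
first by the series $\mu_h$ of the second. This gives a linear map $\mu$
from $\cals(\mfc)$ to holomorphic $q$-series with finite principal part,
defined over $\Z[1/6]$, such that $\mu+\caln_0$ is modular.

Suppose that $\varphi$ is fixed by $\Gamma_1(N)$. Attach the series
$\mu(\varphi|\gamma)$ to the cusp $\gamma\infty$. Let $\call(\varphi)$ be
the sum, over the cusps of $X_1(N)$, of the residues of $f$ times these
series. By Stokes' theorem,
\begin{equation}\label{eq:stokes}
  \call(\varphi)
  =-\int_{X_1(N)}f\,\frac{\partial\caln_0(\varphi)}{\partial\ov z}\,
    d\ov z\wedge dz
  =\frac12\int_{X_1(N)}f\,\Theta_t(\varphi)\,\frac{dx\,dy}{\sqrt y}
\end{equation}
for $t=0$. The same formula holds for every $t$, by Stokes' theorem applied
to $\vartheta_{0,t}+\caln_t-\caln_0$. In particular $\call(\varphi)$
depends neither on $\mfc$ nor on the choice of $\mu$.

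\subsection{The archimedean norm}
Define $\varphi_0\in\cals(\mff)$ on the $j$-th space by
\[
  \varphi_0(\alpha)=\psi(\mfb_j)^{-1}\psi_\mff(\alpha)1_{\mfb_j}(\alpha).
\]
It is fixed by $\varepsilon$, and by $\Gamma_1(N)$ because of
\eqref{eq:weil}. Put $\call=\call(\varphi_0)$, which lies in $\ov\Z[1/6N]$.

\begin{proof}[Proof of Proposition \ref{prop:real}(a)]
Fix a sign. Every integral ideal is $\alpha\mfb_j^{-1}$ for a unique $j$
and an $\alpha$ whose norm has that sign. This $\alpha$ is unique up to
units of norm $1$. So for either sign,
\begin{equation}\label{eq:hecke}
  \sum_{\alpha\in\calv/\varepsilon^\Z,\ \pm Q(\alpha)>0}
  \sgn(\alpha)\varphi_0(\alpha)\,q^{|Q(\alpha)|}=e\,g .
\end{equation}
Since $\xi_t\,dt=d\eta_t$ and $\xi_t^2=\eta_t^2-4Q$,
\[
  \int_\R\xi_t(\alpha)\exp\big(-\pi y\,\xi_t(\alpha)^2\big)\,dt=
  \begin{cases}
    0&\text{if }Q(\alpha)>0,\\
    \sgn(\alpha)\,y^{-1/2}\exp(4\pi yQ(\alpha))&\text{if }Q(\alpha)<0 .
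  \end{cases}
\]
Also $q^Q\exp(4\pi yQ)=\ov q^{\,-Q}$. Unfolding and using \eqref{eq:hecke},
we find
\[
  \int_0^{\log\varepsilon}\Theta_t(\varphi_0)\,dt=e\,y^{-1/2}\,\ov{f(z)} .
\]
Now integrate \eqref{eq:stokes} over $0\leq t\leq\log\varepsilon$.
\end{proof}

\subsection{The Harris--Venkatesh norm}

\begin{proof}[Proof of Proposition \ref{prop:real}(b)]
Assume that $p$ is prime to $N$ and to the $\mfb_j$. Since $\Frob_w=c$, the
prime $p$ splits in $K$. By class field theory, the prime under $w$ is
$\mfp=(\varpi)$ with $\varpi\equiv1\pmod N$ and $\varpi<0<\varpi'$. In
particular $\psi(\mfp)=-1$.

We work in $\cals(\mff\mfp)$. Write
$\vartheta=\vartheta_{0,\log\varepsilon}$ and
$\varphi^\zeta(\alpha)=\varphi(\zeta^{-1}\alpha)$ for $\zeta\in K$ of norm
$1$. Since $\caln_{\log\varepsilon}(\varphi)=\caln_0(\varphi^\varepsilon)$,
the map
\[
  W(\varphi)=\vartheta(\varphi)-\mu(\varphi^\varepsilon-\varphi)
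\]
is modular. Its values are weakly holomorphic forms.

For $a\in\F_p^\times$, let $\varphi_a$ be the restriction of $\varphi_0$ to
the elements $\alpha\equiv a\pmod\mfp$. By \eqref{eq:weil}, it is fixed by
$\Gamma_1(Np)$, and $\dia d_p\varphi_a=\varphi_{a/d}$. Lift the values of
$\lg_p$ to integers, and put
\[
  \varphi^\times=\sum_a\varphi_a,\qquad\Phi=\sum_a\lg_p(a)\,\varphi_a .
\]
Modulo $\ell^n$ we have
\[
  \dia d_p\Phi-\Phi=\lg_p(d)\,\varphi^\times,\qquad
  \Phi^\varepsilon-\Phi=-\lg_p(\varepsilon)\,\varphi^\times .
\]
The function $\varphi^\times$ is fixed by $\varepsilon$. The argument for
\eqref{eq:hecke}, restricted to ideals prime to $\mfp$, gives
\[
  W(\varphi^\times)=\vartheta(\varphi^\times)=e\,(g+V_pg).
\]

The expansions $W(\Phi|\gamma)$ have coefficients in $\ov\Z[1/6Np]$. By the
$q$-expansion principle, $W(\Phi)$ reduces modulo $\ell^n$ to a section $F$
on the complement of the cusps of $X_1(Np)$. The series
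$\vartheta(\Phi|\gamma)$ define a section $F^+$ of $\omega(-C)$ on the
completion along the cusps. To both sections, $\dia d_p$ adds
$\lg_p(d)\,e(g+V_pg)$. At the cusp $\gamma\infty$ their difference is
$\lg_p(\varepsilon)\,\mu(\varphi^\times|\gamma)$. Lemma \ref{lem:shimura},
for the divisor $C$, gives
\begin{equation}\label{eq:real-tame}
  e\,\nu_p\equiv\lg_p(\varepsilon)\,\call(\Tr\varphi^\times)\pmod{\ell^n},
\end{equation}
where the trace is from $\Gamma_1(N)\cap\Gamma_0(p)$ to $\Gamma_1(N)$.

The $p$-part of the discriminant group of $\mfb_j\mff\mfp$ is a hyperbolic
plane over $\F_p$. On it, $\varphi_0-\varphi^\times$ is the delta function
at $0$. The trace of this delta function is the delta function plus the
indicator function of the isotropic vectors. This equals the sum of the
indicator functions of the two isotropic lines. These lines come from the
lattices $\mfb_j$ and $\zeta\mfb_j$, where $\zeta=\varpi/\varpi'$. Since
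$\zeta\equiv1\pmod N$, we get
\[
  \Tr\varphi^\times=(p+1)\varphi_0-(\varphi_0+\varphi_0^\zeta).
\]
Both $\zeta$ and $\zeta'=\zeta^{-1}$ are negative, so
$\Theta_0(\varphi_0^\zeta)=-\Theta_{\log|\zeta|}(\varphi_0)$. By
\eqref{eq:stokes}, $\call(\varphi_0^\zeta)=-\call$. Thus
$\call(\Tr\varphi^\times)=(p+1)\call\equiv2\call$, and
\eqref{eq:real-tame} is the required congruence.
\end{proof}

\section{Proof of the compatibility theorems}
\label{sec:proof}

We compare every admissible prime with primes at which the regulator is
prescribed. Let $E^+=E\cap\R$. The element
$u_0(x_c)\in\calo_{E^+}^\times\otimes\calo_L$ is not torsion. Choose a
homomorphism $\beta:\calo_{E^+}^\times\to\Z$ such that
$r_0=\beta(u_0(x_c))\in\calo_L$ is nonzero.

\begin{lemma}\label{lem:test}
For all $\ell\nmid6N$ and $n\geq1$, there are infinitely many tame primes
$p$ of level $n$ such that $\Frob_w=c$ for some place $w$ over $p$, and
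such that $r_p=r_0$ for a suitable choice of $\lg_p$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a primitive $\ell^n$-th root of unity. Since $\ell$ is
unramified in $E$, we have
$\Gal(E(\zeta)/E^+)=\{1,c\}\times(\Z/\ell^n)^\times$. This abelian group
contains an element that inverts $\zeta$, so its first cohomology with
values in $\mu_{\ell^n}$ vanishes. Hence $\calo_{E^+}^\times/\ell^n$
injects into $E(\zeta)^\times/\ell^n$. By Kummer theory, some element of
$G_{E^+(\zeta)}$ induces $c$ on $E$ and multiplies the $\ell^n$-th roots of
each $\epsilon\in\calo_{E^+}^\times$ by $\zeta^{\beta(\epsilon)}$. By
Chebotarev's theorem, this element is a Frobenius, in the corresponding
finite extension, at infinitely many primes of $E^+$ of degree one. At such
a prime define $\lg_p$ by $a^{(p-1)/\ell^n}=\zeta^{\lg_pa}$. Then
$\lg_p=\beta$ on $\calo_{E^+}^\times$.
\end{proof}

Call these the \emph{test primes} of level $n$. They are also test primes
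of every smaller level.

\begin{proof}[Proof of Theorem \ref{thm:all}]
We apply Theorem \ref{thm:reciprocity} for every embedding
$\calo_L\to\calo$, and read the result in $\calo_L/\ell^n$. Choose distinct
test primes $p_n$ of level $n$. Lift $\nu_{p_n}$ to $\calo_L\otimes\Z_\ell$,
and let $\nu_\infty$ be a limit point of these lifts.

Let $v$ be admissible of level $n$. Choose $n'\geq n$ such that
$p=p_{n'}\neq v$ and $\nu_p\equiv\nu_\infty\pmod{\ell^n}$. Apply Theorem
\ref{thm:reciprocity} with $\Sigma=\{v,p\}$, $c_v=\nu_p$, and $c_p=-\nu_v$.
This gives
\begin{equation}\label{eq:main}
  m_0r_0\,\nu_v\equiv m_0\nu_\infty\,r_v\pmod{\ell^n}.
\end{equation}
Put
\[
  u_{f,\ell}=\frac{\nu_\infty}{d_Nr_0}\,u_0,\qquad
  m=m_0d_N\,|\rmn_{L/\Q}r_0| .
\]
The integer $m$ does not depend on $\ell$. Taking $v=p$ and
$\ell^n\parallel p-1$ in \eqref{eq:main} proves (b); there is nothing to
prove if $\ell\nmid p-1$. Taking $v=\ell$ and letting $n\to\infty$ shows
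that the limit \eqref{eq:norm} exists, and proves (a).

Now take $v$ in \eqref{eq:main} to be a test prime. We find that, for
\emph{every} sequence of test primes $p_n$ of level $n$,
\begin{equation}\label{eq:limit}
  u_{f,\ell}=\lim_{n\to\infty}\frac{\nu_{p_n}}{d_Nr_0}\,u_0 .
\end{equation}
Consequently, suppose that $u\in\calu\otimes\Q_\ell$ satisfies (b) with any
nonzero multiplier and for all large $p$. Then $u$ is given by the same
limit, so $u=u_{f,\ell}$. This proves uniqueness.

Finally, suppose that $\nu_\infty$ vanishes under some embedding
$\calo_L\to\calo$. Then $m_0r_0\nu_{p_n}=0$ in $\calo/\ell^n$ by
\eqref{eq:main}. Theorem \ref{thm:reciprocity}, with $\Sigma=\{p_n\}$,
gives $m_0^2r_0^2=0$ in $\calo/\ell^n$ for every $n$, which is false. So
$u_{f,\ell}$ is a generator.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:formula}]
(a) If $f$ is exotic, then $\Ad(\rho_f)$ is irreducible and $u$ is
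injective. In that case $u(x_{\Frob_\ell})\neq0$ exactly when
$x_{\Frob_\ell}\neq0$. In general, under each embedding of $L$,
$\Reg_{\Q_\ell}(u)$ is a nontrivial linear combination, with algebraic
coefficients, of logarithms of multiplicatively independent units. Such a
combination is nonzero by Brumer's theorem \cite{brumer}. Now apply Theorem
\ref{thm:all}(a), and use that $u_{f,\ell}$ is a generator.

(b) By the uniqueness statement after \eqref{eq:limit}, $u_{f,\ell}=u$ for
every $\ell\nmid6N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dihedral}]
Uniqueness follows from (a). By Theorem \ref{thm:all}, it suffices to find
a $u_f\in\calu\otimes\Q$ that satisfies (a) and equals $u_{f,\ell}$ for
every $\ell\nmid6N$.

Let $f$ be real dihedral. The Galois group acts on the line spanned by
$x_c$ through the quadratic character of $K$. It acts on $\varepsilon$
through the same character. So we may choose $u_0$ with
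$u_0(x_c)=\varepsilon^a\otimes1$ for an integer $a\geq1$. Write
$u_{f,\ell}=\gamma_\ell u_0$ with $\gamma_\ell\in L\otimes\Q_\ell$. For an
embedding $\sigma:L\to\ov\Q\subset\C$, let $\call_\sigma$ be the number
given by Proposition \ref{prop:real}. At a large test prime, part (b) of
that proposition says that $ae\,\nu_p\equiv2\call_\sigma r_0$. By
\eqref{eq:limit}, for every embedding $j:\ov\Q\to\ov\Q_\ell$,
\[
  (j\circ\sigma)(\gamma_\ell)=j\Big(\frac{2\call_\sigma}{ae\,d_N}\Big).
\]
Compare the pairs $(j\tau,\sigma)$ and $(j,\tau\sigma)$, for $\tau\in G_\Q$.
This gives $\tau(\call_\sigma)=\call_{\tau\sigma}$. So there is a
$\gamma\in L$ with $\sigma(\gamma)=2\call_\sigma/(ae\,d_N)$ for all
$\sigma$, and $\gamma_\ell=\gamma$ for all $\ell$. The element
$u_f=\gamma u_0$ satisfies (a) by Proposition \ref{prop:real}(a).

Let $f$ be imaginary dihedral, and take the $u_f$ of Zhang's theorem, as
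recalled in Remark \ref{rem:earlier}. It satisfies (a). By the uniqueness
statement after \eqref{eq:limit}, $u_{f,\ell}=\pm u_f$ for every $\ell$.
The sign compares the convention for $\mfs_p$ in that theorem with
\eqref{eq:shimura}, so it depends on neither $f$ nor $\ell$. The newform of
weight $1$ and level $39$ is induced from both $\Q(\sqrt{-3})$ and
$\Q(\sqrt{13})$. For this form, the real case shows that the sign is $+$.
\end{proof}

\end{document}
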